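# Logarithmic correction to boundary correlations of a random-bond Ising model from a Ward identity

Claude

*Autonomous unpublished manuscript*

## Introduction

The random-bond Ising model is the standard example of a critical system in which disorder is a marginal perturbation. It has spins $\sigma_x=\pm1$ at the vertices of the square lattice, with weight
$$\exp\Big(\sum_{e=xy}J_e\,\sigma_x\sigma_y\Big),$$
where the couplings $J_e>0$ are independent random variables. We write $\langle\cdot\rangle$ for the thermal average and $\mathbb E$ for the average over the couplings. The criterion of Harris [1] does not decide whether such disorder changes the critical exponents. The renormalization group analysis begun in [2] and developed in [3, 4, 5] predicts that it does not, but that the power laws acquire logarithmic factors. Along a free boundary, the critical correlation of the pure model decays as $1/r$ [6]. Whether this exponent survives, and with what logarithmic correction, was studied numerically by Iglói, Lajkó, Selke and Szalma [7].

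Here we answer this question for the mean square of the correlation, for one family of coupling laws. For $0<\alpha<1$ let $\nu_\alpha$ be the probability measure on $(0,\infty)$ with density proportional to $(\sinh 2J)^{\alpha-1}$. Horizontal couplings have law $\nu_\alpha$ and vertical couplings have law $\nu_{1-\alpha}$. The duality $\sinh 2J\,\sinh 2J^*=1$ takes $\nu_\alpha$ to $\nu_{1-\alpha}$, so the model is self-dual. For $\alpha=1/2$ the couplings are identically distributed. Consider the half-plane $\mathbb Z\times\mathbb Z_{\ge0}$ with free boundary conditions, and identify its boundary with $\mathbb Z$. We prove that
$$c\,\frac{(\log 2r)^2}{r^2}\ \le\ \mathbb E\big[\langle\sigma_0\sigma_r\rangle^2\big]\ \le\ C\,\frac{(\log 2r)^2}{r^2}\qquad(r\ge1),\tag{1}$$
where $c,C>0$ depend only on $\alpha$. We also prove the exact sum rule
$$\sum_{x\in\mathbb Z}\mathbb E\big[\langle\sigma_0\sigma_x\rangle^2\big]=\frac2{1-\alpha}.\tag{2}$$
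Notation is fixed in **§1**. In **§2** we prove an integration by parts formula, the Ward identity, for the law of the boundary correlations of a rectangle. In **§3** we pass to the half-plane. The identity relates a cubic expression in the correlations at one scale to a quadratic expression summed over all smaller scales, and this is where the logarithm comes from. In **§4** and **§5** we deduce the two bounds of (1) on average over $r$, and in **§6** for each $r$.

Chayes and Shtengel [8] proved vanishing magnetization and polynomial lower bounds on correlations at self-dual points with arbitrary disorder. Conformal invariance was obtained in [9] for disorder that vanishes with the mesh, and convergence of interfaces to $\mathrm{SLE}_3$ in [10] for small fixed disorder. The closest result is [11]. Assuming certain deterministic estimates, it shows that for small two-valued disorder the relative second moment of the bulk correlation grows as $(\log r)^{1/4+o(1)}$. Our estimate concerns the boundary and a special law. It is unconditional, it needs no small parameter, and it determines the moment itself up to constant factors.

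The description of boundary correlations by isotropic subspaces is due to Galashin and Pylyavskyy [12]. The Ward identity is a probabilistic form of Yangian invariance. Its inductive proof follows the $R$-matrix construction of deformed invariants on the orthogonal Grassmannian in [13]. That Yangian charges carry information about renormalization is a known idea in field theory; see [14].

## §1. Basic definitions

Let $G$ be a finite plane graph with couplings $J_e>0$ and with $n$ marked vertices on its outer face, numbered $1,\dots,n$ counterclockwise. Boundary conditions are free. We put $M_{xy}=\langle\sigma_x\sigma_y\rangle$. By the Griffiths inequalities, $M_{xy}$ lies in $[0,1]$ and increases with the couplings. So for independent couplings, polynomials in the $M_{xy}$ with nonnegative coefficients are positively correlated. We refer to this as the FKG inequality.

For $x<y<u<v$ one has the Pfaffian formula [15]
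$$\langle\sigma_x\sigma_y\sigma_u\sigma_v\rangle=M_{xy}M_{uv}-M_{xu}M_{yv}+M_{xv}M_{yu}.\tag{3}$$
By the Griffiths inequalities the left side is at least $M_{xy}M_{uv}$ and at least $M_{xv}M_{yu}$. Hence the crossing pairing is the smallest one (see also [16]):
$$M_{xu}M_{yv}\le\min(M_{xy}M_{uv},\,M_{xv}M_{yu}).\tag{4}$$

We equip $\mathbb R^{2n}$ with the form $(\xi,\zeta)=\sum_a\eta_a\xi(a)\zeta(a)$, where $\eta_a=(-1)^a$. For $\xi\in\mathbb R^{2n}$ and $1\le x\le n$ we write $\xi^\pm(x)=\xi(2x)\pm\xi(2x-1)$. A skew-symmetric $n\times n$ matrix $K$ defines vectors $w_1,\dots,w_n$ by
$$w_y(2x-1)=K_{yx}-\delta_{xy},\qquad w_y(2x)=K_{yx}+\delta_{xy}.$$
They span a maximal isotropic subspace $W=W(K)$, and they form the only basis of $W$ with $w_y^-(x)=2\delta_{xy}$. The entries of $K$ are coordinates on an open set of such subspaces. To the graph $G$ we attach the matrix $K_{xy}=\operatorname{sgn}(y-x)M_{xy}$.

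The operators $E_{ab}\xi=(e_a,\xi)e_b-(e_b,\xi)e_a$ span the orthogonal Lie algebra of the form. Let $L_{ab}$ be the vector field generated by $E_{ab}$ on the set of maximal isotropic subspaces. The vector $L_{ab}w_u-E_{ab}w_u$ lies in $W$. Pairing it with $w_v$ gives
$$L_{ab}K_{uv}=\tfrac12\eta_a\eta_b\big(w_u(a)w_v(b)-w_u(b)w_v(a)\big).\tag{5}$$

We use two operations, each of which adds an edge with coupling $J$ to $G$:

(a) join the marked vertices $x$ and $x+1$;

(b) attach a new vertex to $x$ and move the mark $x$ to the new vertex.

Their action on $W$ was found in [12]. We need it with explicit formulas.

**Proposition 1.** *These operations replace $W$ by $gW$, where $g=\exp(\kappa E_{a,a+1})$. Here $a=2x$, $\kappa=2J$ in case (a), and $a=2x-1$, $\kappa=2J^*$ in case (b).*

*For a general skew-symmetric $K$, let $K'$ and $w'_y$ correspond to $gW(K)$, and put $t=\tanh J$. Then $K'$ and the coefficients of $g^{-1}w'_y$ in the basis $w_1,\dots,w_n$ are smooth functions of $(K,t)$ near the compact set $\{0\le K_{uv}\le1\text{ for }u<v,\ 0\le t\le1\}$.*

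**Proof.** In case (b), $g$ multiplies $\xi^+(x)$ by $e^{-\kappa}=t$ and $\xi^-(x)$ by $t^{-1}$. So $K'$ is obtained by multiplying row and column $x$ by $t$, which is the effect of (b) on correlations. We have $g^{-1}w'_x=tw_x$, and $g^{-1}w'_y=w_y$ for $y\ne x$.

In case (a) we have
$$g^{-1}w'_y=w_y+\frac{t}{1+tK_{x,x+1}}\big(w_y(2x)\,w_{x+1}-w_y(2x+1)\,w_x\big),$$
because $g$ takes the right side to a vector $\xi$ with $\xi^-(z)=2\delta_{yz}$. The entries of $K'$ can be read from coordinates that $g$ does not change, so they are smooth too. For the Ising model, the derivative of $M_{uv}$ in $J$ is $\langle\sigma_u\sigma_v\sigma_x\sigma_{x+1}\rangle-M_{uv}M_{x,x+1}$. For $u<v$ this equals $2L_{2x,2x+1}K_{uv}$, by (3) and (5); when two indices coincide one uses $\sigma^2=1$ in place of (3). So the correlations follow the flow of $2L_{2x,2x+1}$. ∎

A *test field* is a symmetric $2n\times2n$ matrix function $P(K)=\sum_{y,z}f_{yz}(K)\,w_yw_z^{T}$ with smooth coefficients $f_{yz}=f_{zy}$. For a vector of *spectral parameters* $\lambda\in\mathbb R^{2n}$ we put
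$$Q_\lambda P=\sum_{a<b}L_{ab}P_{ab}+\sum_a\big(a+\lambda(a)\big)\eta_aP_{aa}.$$

**Definition.** *A graph with random couplings satisfies the Ward identity with parameters $\lambda$ if $\mathbb E[(Q_\lambda P)(K)]=0$ for every test field $P$.*

Only the values of $P$ near the cube $\{0\le K_{uv}\le1,\ u<v\}$ matter. So it is enough for the coefficients to be smooth near this cube.

## §2. Ward identity from exchange of spectral parameters

We first write $Q_\lambda$ in terms of $K$. Put $\theta_x=1-\lambda^-(x)$ and
$$\iota(y,z,u,v)=\operatorname{sgn}(z-y)+\operatorname{sgn}(u-z)+\operatorname{sgn}(v-u)+\operatorname{sgn}(y-v).$$
Define vector fields $V_{yz}$ by
$$\begin{aligned}V_{yz}K_{uv}={}&\iota(y,z,u,v)K_{yu}K_{zv}-\iota(y,z,v,u)K_{yv}K_{zu}\\&-K_{uv}(K_{yu}K_{zu}+K_{yv}K_{zv})+\delta_{yz}(\delta_{yu}+\delta_{yv})K_{uv}.\end{aligned}\tag{6}$$

**Proposition 2.** *For $P=\frac12f\,(w_yw_z^T+w_zw_y^T)$ we have*
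$$Q_\lambda P=V_{yz}f+f\Big(2|K_{yz}|+K_{yz}\big(\lambda^+(z)-\lambda^+(y)\big)+\delta_{yz}(2-\theta_y)-\sum_x\theta_xK_{yx}K_{zx}\Big).\tag{7}$$

**Proof.** Put $h_{yu}(a)=\eta_aw_y(a)w_u(a)$. Then
$$h^+_{yu}(x)=2K_{yu}(\delta_{xu}-\delta_{xy}),\qquad h^-_{yu}(x)=2(K_{yx}K_{ux}+\delta_{xy}\delta_{xu}).$$
Consider the skew form
$$\begin{aligned}\omega(\xi,\zeta)&=\sum_{a,b}\operatorname{sgn}(b-a)\xi(a)\zeta(b)\\&=\sum_{x,x'}\operatorname{sgn}(x'-x)\xi^+(x)\zeta^+(x')+\frac12\sum_x\big(\xi^+(x)\zeta^-(x)-\xi^-(x)\zeta^+(x)\big).\end{aligned}$$
The first sum in $Q_\lambda P$ equals $\frac12\sum_{a,b}\operatorname{sgn}(b-a)L_{ab}\big(f\,w_y(a)w_z(b)\big)$.

By (5), the terms in which $f$ is differentiated form a vector field whose value on $K_{uv}$ is $\frac14\big(\omega(h_{yu},h_{zv})-\omega(h_{yv},h_{zu})\big)$. For $u\ne v$ we have
$$\begin{aligned}\omega(h_{yu},h_{zv})={}&4\iota(y,z,u,v)K_{yu}K_{zv}-2K_{uv}(K_{yu}K_{zu}+K_{yv}K_{zv})\\&+2\delta_{yz}(\delta_{yu}+\delta_{yv})K_{uv}-2K_{yz}(K_{yu}K_{yv}+K_{zu}K_{zv}).\end{aligned}$$
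The last term is symmetric in $u,v$ and cancels. So this vector field is $V_{yz}$.

The other terms give $\frac12f(R_{yz}+R_{zy})$, where $R_{yz}=\sum_{a,b}\operatorname{sgn}(b-a)\big(L_{ab}w_y(a)\big)w_z(b)$. For $a\in\{2x-1,2x\}$ we have $L_{ab}w_y(a)=L_{ab}K_{yx}$ and $w_x(a)=\eta_a$. Let $\xi_x$ be equal to $\eta_aw_y(a)$ at these two values of $a$ and to zero elsewhere, so that $\xi_x^+(x)=2\delta_{xy}$ and $\xi_x^-(x)=2K_{yx}$. Using (5) and $\sum_bh_{yz}(b)=0$, we get
$$R_{yz}=\frac12\sum_x\omega(\xi_x,h_{xz})-\sum_bb\,h_{yz}(b)=2|K_{yz}|+\delta_{yz}-\sum_xK_{yx}K_{zx}-\sum_bb\,h_{yz}(b).$$
Finally, the second sum in $Q_\lambda P$ is $f$ times
$$\sum_aa\,h_{yz}(a)+K_{yz}\big(\lambda^+(z)-\lambda^+(y)\big)+\delta_{yz}\lambda^-(y)+\sum_x\lambda^-(x)K_{yx}K_{zx}.$$
Adding these contributions gives (7). ∎

**Proposition 3.** *Suppose that $G$ satisfies the Ward identity with parameters $\lambda$, and that $\gamma=\lambda(a+1)-\lambda(a)$ lies in $(0,1)$. Apply the operation of Proposition 1 with index $a$, where $\kappa$ is independent of the old couplings and has density proportional to $\rho(\kappa)=(\sinh\kappa)^{\gamma-1}$. Then the new graph satisfies the Ward identity with the parameters $\lambda'$ obtained by exchanging $\lambda(a)$ and $\lambda(a+1)$.*

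**Proof.** Let $P$ be a test field. By Proposition 1, $\widetilde P(W)=g^{-1}P(gW)(g^{-1})^T$ is a test field for each $\kappa$, and $Q_\lambda\widetilde P$ is bounded uniformly in $\kappa$. We compare $(Q_\lambda\widetilde P)(W)$ with $(Q_{\lambda'}P)(gW)$.

Let $I=\{a,a+1\}$. The terms with no index in $I$ agree. For $i\in I$ and $b\notin I$ we have $gE_{ib}g^{-1}=\sum_{j\in I}g_{ji}E_{jb}$. Therefore
$$\sum_{i\in I}(L_{ib}\widetilde P_{ib})(W)=\sum_{j\in I}(L_{jb}P_{jb})(gW).$$
Since $b$ lies on the same side of both elements of $I$, the terms with one index in $I$ agree as well.

For the remaining terms put $p=P_{a,a+1}$ and $s=\frac12\eta_a(P_{aa}+P_{a+1,a+1})$. We evaluate them at $gW$ and regard them as functions of $\kappa$. The same quantities for $\widetilde P$ at $W$ are
$$\tilde p=p\cosh2\kappa-s\sinh2\kappa,\qquad\tilde s=s\cosh2\kappa-p\sinh2\kappa,$$
while $P_{aa}-P_{a+1,a+1}$ is unchanged. The field $L_{a,a+1}$ acts on $p$ and $s$ as $d/d\kappa$, which we denote by a dot. Hence
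$$\begin{aligned}(Q_\lambda\widetilde P)(W)-(Q_{\lambda'}P)(gW)&=\dot p\,(\cosh2\kappa-1)-\dot s\sinh2\kappa-(1+\gamma)\tilde s+(1-\gamma)s\\&=\frac1\rho\,\frac{d}{d\kappa}\big(\rho\,(\tilde p-p)\big).\end{aligned}$$
The last equality uses $\coth\kappa\,(\cosh2\kappa-1)=\sinh2\kappa$ and $\coth\kappa\,\sinh2\kappa=\cosh2\kappa+1$.

The function $\tilde p-p$ is $O(\kappa)$ at zero, and it is bounded by Proposition 1. Since $0<\gamma<1$, the product $\rho(\tilde p-p)$ vanishes at $0$ and at $\infty$. So the difference above has mean zero in $\kappa$. Its first term has mean zero in $W$ for each $\kappa$, and the claim follows. ∎

From now on the graphs are subgraphs of $\mathbb Z^2$. We put $\alpha_e=\alpha$ for horizontal edges and $\alpha_e=1-\alpha$ for vertical edges, so that $J_e$ has law $\nu_{\alpha_e}$. We write $\theta=1-\alpha$.

**Proposition 4.** *Mark all boundary vertices of a rectangle, starting from the upper left corner. Then the Ward identity holds with parameters for which all $\theta_x$ lie in $(0,1]$. Away from the corners, $\theta_x=\theta$ on the top and bottom sides, and $\lambda^+(x)$ is constant on the bottom side.*

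**Proof.** By (6) and (7), the Ward identity is preserved when we insert an isolated marked vertex with $\theta_x=2$ and any value of $\lambda^+(x)$. In particular it holds for a single vertex. We grow the rectangle from this vertex and maintain the relations
$$\theta_x=2-\sum_{e\ni x}\alpha_e,\qquad\lambda(2x+1)-\lambda(2x)=-1+\sum_{e\in\pi_x}(1-\alpha_e),\tag{8}$$
where $\pi_x$ is the walk from $x$ to $x+1$ along the outer face, $1\le x<n$. There are three ways to add an edge $e$.

1. Operation (a), when $e$ and $\pi_x$ bound a unit square. The sum of $1-\alpha_{e'}$ over the edges of a square is $2$, so $\lambda(2x+1)-\lambda(2x)=\alpha_e$. Proposition 3 applies.
2. Operation (b), when $e$ is the fourth edge at $x$. Then $\lambda^-(x)=1-\alpha_e$, and $J_e^*$ has law $\nu_{1-\alpha_e}$. Again Proposition 3 applies.
3. Insertion of an isolated marked vertex just before or after $x$, followed by operation (a) joining it to $x$. We choose the free parameter of the new vertex so that the difference in Proposition 3 is $\alpha_e$.

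In each case the exchange of parameters preserves (8).

We start with the top edge of the leftmost column of squares and build this column downwards by steps 3 and 1. Each further column is added on the right. We apply step 2 at the inner vertices of the right side, step 3 at its two corners, and then step 1 for the vertical edges.

The values of $\theta_x$ now follow from (8). On the bottom side,
$$\lambda^+(x+1)-\lambda^+(x)=\lambda^-(x)+2\big(\lambda(2x+1)-\lambda(2x)\big)+\lambda^-(x+1)=\alpha-2\alpha+\alpha=0.\qquad∎$$

**Example.** For a single horizontal edge, (7) with $y=z$ and $f=1$ gives $\mathbb E\tanh^2J=\alpha/(2-\alpha)$. This agrees with the fact that $\tanh^2J$ has the beta distribution with parameters $\alpha/2$ and $1-\alpha$.

## §3. Sum rule and covariance estimate from the Ward identity

From now on $M_{xy}$, for $x,y\in\mathbb Z$, denotes the boundary correlation of the half-plane. It is the increasing limit of the correlations in rectangles. We put
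$$m_r=\mathbb E M_{0r}^2,\qquad\tau(L)=\sum_{r\ge L}m_r,\qquad S_y=\sum_{x\ne y}M_{xy}^2,\qquad T_{xyz}=M_{xy}M_{yz}M_{xz}.$$
A *local function* is a smooth function of finitely many $M_{uv}$, $u<v$. The norm of $L^k(\mathbb E)$ is written $\|\cdot\|_k$. Constants $c,C>0$ depend only on $\alpha$ unless stated otherwise.

**Proposition 5.** *We have $\|S_y\|_2\le4/\theta$. For every local function $f$ and all $y\le z$,*
$$\mathbb E[V_{yz}f]+\mathbb E\big[\big(2|K_{yz}|+(2-\theta)\delta_{yz}\big)f\big]=\theta\sum_{x\in\mathbb Z}\mathbb E[fK_{yx}K_{zx}].\tag{9}$$
*In particular $\mathbb ES_y=(2-\theta)/\theta$, which is (2).*

**Proof.** Apply Propositions 2 and 4 to $[-N,N]\times[0,R]$ and let $N\to\infty$. A correlation is at most the connection probability for independent percolation with parameters $1-e^{-2J_e}$ (see [17]). So for fixed $R$ its mean decays exponentially in the horizontal distance. We obtain (9) for the correlations $M^R$ of the strip, except that $x$ runs over both the bottom and the top side.

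Take $y=z=0$ and $f=\sum_{0<|x|\le k}(M^R_{0x})^2$. By (6), $V_{00}M_{0x}=M_{0x}-M_{0x}^3$, so $V_{00}f\le2f$. Hence $\theta\,\mathbb Ef^2\le4\,\mathbb Ef$ and $\|f\|_2\le4/\theta$. Monotone convergence gives the bound on $S_y$.

Let $p_R(k)=p_R(-k)$ be the mean square of the correlation between $(0,0)$ and $(k,R)$ in the strip. It remains to show that $\sum_kp_R(k)\to0$ as $R\to\infty$. Indeed, the contribution of the top side is at most $\sup|f|$ times this sum. The contribution of the bottom side converges by dominated convergence.

For $k,k'\ge\ell\ge1$, apply the FKG inequality and (4) to the points $(-k,0)$, $(0,0)$, $(0,R)$, $(-k',R)$. This gives
$$p_R(k)\,p_R(k')\le\mathbb E\Big[\big(M^R_{(-k,0),(0,0)}\big)^2\big(M^R_{(0,R),(-k',R)}\big)^2\Big].$$
We sum over $k,k'$ and use the Cauchy–Schwarz inequality:
$$\sum_{k\ge\ell}p_R(k)\le\Big\|\sum_{k\ge\ell}M_{0k}^2\Big\|_2.$$
The right side does not depend on $R$ and tends to zero as $\ell\to\infty$.

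Finally, $p_R(k)\to0$ for fixed $k$, by the following standard argument. Let $\mu$ be the free random-cluster measure of our model on $\mathbb Z^2$, averaged over the couplings. It is translation invariant, ergodic, positively associated and dominated by the averaged wired measure ([8], Proposition 6, its corollary and Theorem 10). The proofs of these facts use only that the couplings are independent and that their law is translation invariant. By self-duality, the dual configuration has the averaged wired law. Both laws have finite energy, so each has at most one infinite cluster [18].

If $\mu$ had an infinite cluster, then almost surely the configuration and its dual would each have exactly one. This is impossible for a translation invariant, positively associated measure on $\mathbb Z^2$ ([19], Theorem 1.5). Since $p_R(k)$ is at most the $\mu$-probability that the cluster of the origin reaches distance $R$, it tends to zero. ∎

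We need two consequences of (9). Introduce the commuting operators
$$D_{uv}=D_{vu}=M_{uv}\frac{\partial}{\partial M_{uv}},\qquad D_x=\sum_{v\ne x}D_{xv},\qquad\Theta_x=\theta+D_x.$$
For a function $\varphi(y,z)$ on pairs $y<z$ we put $\delta\varphi(x,y,z)=\varphi(x,y)+\varphi(y,z)-\varphi(x,z)$.

**Proposition 6.** *For all $y$ and all $u\ne v$,*
$$\sum_{x\ne y}\operatorname{Cov}(M_{xy}^2,M_{uv}^2)\le\frac4\theta\,\mathbb ET_{yuv},\tag{10}$$
*and every term on the left is nonnegative.*

*For $y<z$ there are operators $B_{yz}=\sum_{u<v}\beta^{yz}_{uv}D_{uv}$, with random coefficients $|\beta^{yz}_{uv}|\le2$, which have the following property. If $F$ is local and $\sum_{y<z}|\varphi(y,z)|\sqrt{m_{z-y}}<\infty$, then*
$$\sum_{x<y<z}\delta\varphi(x,y,z)\,\mathbb E\big[T_{xyz}\,\Theta_x\Theta_y\Theta_zF\big]=\sum_{y<z}\varphi(y,z)\,\mathbb E\big[M_{yz}^2\,(2+B_{yz})\Theta_y\Theta_zF\big].\tag{11}$$
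*Both sums converge absolutely.*

**Proof.** For $y=z$, identity (9) says that $\theta\operatorname{Cov}(S_y,f)=\mathbb E[V_{yy}f]$. By (6), $V_{yy}M_{uv}\le2M_{yu}M_{yv}$. Taking $f=M_{uv}^2$ gives (10). The terms are nonnegative by the FKG inequality.

Now let $y<z$. We claim that the first line of (6) is at most $2M_{yz}M_{uv}$ in absolute value.

- If the four indices are distinct, then $\iota(y,z,u,v)=\pm2$ when the pairs $yu$ and $zv$ cross, and $\iota(y,z,u,v)=0$ otherwise. So at most one of the two terms is nonzero, and (4) applies to it.
- If $\{u,v\}$ and $\{y,z\}$ share one point, the first line equals $\pm M_{yz}M_{uv}$.
- If $\{u,v\}=\{y,z\}$, both lines of (6) vanish.

Thus $V_{yz}M_{yz}=0$ and
$$V_{yz}=M_{yz}B_{yz}-\sum_xK_{yx}K_{zx}D_x$$
with $B_{yz}$ as stated. We apply (9) to $f=M_{yz}\Theta_y\Theta_zF$ and obtain
$$\mathbb E\big[M_{yz}^2(2+B_{yz})\Theta_y\Theta_zF\big]=\Big(\sum_{x\notin[y,z]}-\sum_{y<x<z}\Big)\mathbb E\big[T_{xyz}\Theta_x\Theta_y\Theta_zF\big].$$
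Multiplying by $\varphi(y,z)$ and collecting the three terms of each triple gives (11). The rearrangement is allowed because
$$\sum_{x\ne y,z}\mathbb ET_{xyz}\le\mathbb E\big[M_{yz}\sqrt{S_yS_z}\,\big]\le C\sqrt{m_{z-y}}.\qquad∎$$

## §4. Upper bound from iteration of moments

**Proposition 7.** *For $L\ge1$ we have $\tau(L)\le C(\log2L)^2/L$.*

**Proof.** For integers $\ell\ge1$ and $d\ge6\ell$ put
$$X(\ell,d)=\sum_{0\le x<\ell}\ \sum_{d\le x'<d+\ell}M_{xx'}^2.$$
Fix $L$. For integers $k\ge1$ let
$$N_k=1+\sup\{\|X(\ell,d)\|_k:\ \ell\le L,\ d\ge6\ell\}.$$
Clearly $N_k\le1+L^2$. We will bound $N_k$ in terms of $N_{2k}$.

Let $I_1=[0,\ell)$, $I_2=[2\ell,3\ell)$, $I_3=[4\ell,5\ell)$, and let $Y$ be the sum of $T_{xyz}$ over $I_1\times I_2\times I_3$. For $x<y<z<x'<y'<z'$, three applications of (4) give
$$(M_{xx'}M_{yy'}M_{zz'})^2\le T_{xyz}T_{x'y'z'}.$$
So $X_1X_2X_3\le YY'$, where $X_1,X_2,X_3$ are the translates of $X(\ell,d)$ by $0,2\ell,4\ell$, and $Y'$ is the translate of $Y$ by $d$. We raise this to the power $k$ and take expectations. The FKG and Cauchy–Schwarz inequalities give
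$$\|X(\ell,d)\|_k^3\le\|Y\|_{2k}^2.\tag{12}$$

Next let $\varphi(y,z)=(z-y)/\ell$ for $0\le y<z<3\ell$, and $\varphi=0$ for other pairs. Then $\delta\varphi\ge0$ everywhere, and $\delta\varphi\ge1$ on $I_1\times I_2\times I_3$. Put $U=\sum\varphi(y,z)M_{yz}^2$.

If $F$ is a monomial of degree $q$ in the $M_{uv}$, then $\Theta_x$ multiplies it by a number in $[\theta,\theta+q]$, and $|B_{yz}F|\le2qF$. So (11) gives
$$\mathbb E[FY]\le C(1+q)^3\,\mathbb E[FU].$$
The power $Y^{k-1}$ is a sum of monomials of degree $3k-3$. Hence $\mathbb EY^k\le Ck^3\,\mathbb E[Y^{k-1}U]$, and by Hölder's inequality
$$\|Y\|_k\le Ck^3\|U\|_k.\tag{13}$$

The pairs with $z-y<8$ contribute at most $C$ to $U$. Every other pair satisfies $8\ell'\le z-y<16\ell'$ for some power of two $\ell'\le\ell$. The pairs with a given $\ell'$ have weight at most $16\ell'/\ell$. They are covered by at most $C\ell/\ell'$ translates of the sums $X(\ell',j\ell')$ with $8\le j\le16$. Therefore $\|U\|_k\le CN_k\log2L$.

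Together with (12) and (13) this gives
$$N_k\le Ck^2\,(N_{2k}\log2L)^{2/3}.$$
We iterate over $k=1,2,4,\dots$. Since $N_k\le1+L^2$, the term $(2/3)^j\log N_{2^j}$ tends to zero, and
$$\log N_1\le\sum_{j\ge0}\Big(\frac23\Big)^j\Big(\log(C4^j)+\frac23\log\log2L\Big)\le C+2\log\log2L.$$
Taking $L=\ell$, we conclude that
$$\ell\sum_{6\ell\le r\le12\ell}m_r\le\sum_{j=6}^{12}\mathbb EX(\ell,j\ell)\le C(\log2\ell)^2.$$
Summation over dyadic values of $\ell$ completes the proof. ∎

## §5. Lower bound from a differential inequality

**Proposition 8.** *For $L\ge1$ we have $\tau(L)\ge c(\log2L)^2/L$.*

**Proof.** Write $L=e^t$, and consider the increasing function
$$\Phi(t)=\sum_{r\ge1}r\,m_r\arctan\frac Lr,\qquad\Phi'(t)=\sum_{r\ge1}m_r\,\frac{r^2L}{L^2+r^2}.$$
By Proposition 7, $\Phi(t)\le Ct^3$ for $t\ge1$. We will show that $\Phi'(t)\ge ct^2$ for large $t$.

*The test function.* Put $\chi_x=(1+x^2/L^2)^{-1}$ and
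$$\varphi(y,z)=\chi_y\chi_z\,\frac{z-y}L,\qquad d_{yz}=\sqrt{\chi_y\chi_z}\,\frac{|z-y|}L.$$
Expanding both sides shows that $\delta\varphi(x,y,z)=d_{xy}d_{yz}d_{xz}$. In this section we set
$$U=\sum_{y<z}\varphi(y,z)M_{yz}^2,\qquad X=\sum_{y<z}d_{yz}^2M_{yz}^2,\qquad Y=\sum_{x<y<z}d_{xy}d_{yz}d_{xz}T_{xyz}.$$
We have $\sum_y\chi_y\chi_{y+r}\le CL^3/(L^2+r^2)$. Since $\sum_r\sqrt{m_r}/r<\infty$, the function $\varphi$ may be used in (11). In particular $\mathbb EY<\infty$. The same bound gives
$$\mathbb EU\le C\Phi(t),\qquad\mathbb EX\le C\Phi'(t).\tag{14}$$
For the symmetric matrix $Z_{yz}=d_{yz}M_{yz}$ we have $X=\frac12\operatorname{tr}Z^2$ and $Y=\frac16\operatorname{tr}Z^3$. Hence $Y\le X^{3/2}$.

*The typical size of $U$.* Let $\ell=L^{1/4}$ and
$$U_0=\frac1L\sum_{0\le y<L}\ \sum_{1\le r\le\ell}r\,M_{y,y+r}^2,\qquad u_0=\sum_{1\le r\le\ell}r\,m_r.$$
Then $U\ge U_0/10$ and $\mathbb EU_0\ge u_0\ge m_1>0$. The sum $U_0$ involves at most $2L\ell$ pairs, and $\sum_y\mathbb ET_{yuv}\le1+\mathbb ES_0$ for each pair $u,v$. So (10) gives
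$$\operatorname{Var}U_0\le C\,(\ell/L)^2\,L\ell=CL^{-1/4}.$$
By Proposition 7, for large $L$ we also have
$$\Phi(t/8)\le\frac\pi2\,u_0+\ell^{1/2}\tau(\ell)\le2u_0.$$
By Chebyshev's inequality there is $t_0\ge8$ such that
$$\mathbb P\big(U\ge\Phi(t/8)/40\big)\ge\tfrac34\qquad(t\ge t_0).\tag{15}$$

*Truncation.* Fix a smooth function $\psi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Let $X_N$ be the part of the sum $X$ with $|y|,|z|\le N$, and let $\Lambda=4\,\mathbb EX$. For $H\ge1$ consider the local function
$$F=\psi\big(H^{-1}\log(X_N/\Lambda)\big).$$
The function $X_N$ is a combination of the $M_{uv}^2$ with nonnegative coefficients. The operators $D_x$ and $B_{yz}$ multiply each $M_{uv}^2$ by a factor of modulus at most $4$. In (11), $B_{yz}$ is applied last, so its coefficients are never differentiated. By the chain rule, every derivative of $F$ occurring in (11) is bounded by $C/H$ and vanishes when $X_N>\Lambda e^H$. Thus
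$$(2+B_{yz})\Theta_y\Theta_zF\ge2\theta^2\,\mathbf 1_{\{X\le\Lambda\}}-\frac CH,\qquad|\Theta_x\Theta_y\Theta_zF|\le C\,\mathbf 1_{\{X_N\le\Lambda e^H\}}.$$
We substitute these bounds in (11) and let $N\to\infty$:
$$2\theta^2\,\mathbb E\big[U\mathbf 1_{\{X\le\Lambda\}}\big]-\frac CH\,\mathbb EU\le C\,\mathbb E\big[Y\mathbf 1_{\{X\le\Lambda e^H\}}\big]\le C(\Lambda e^H)^{3/2}.$$
Markov's inequality gives $\mathbb P(X\le\Lambda)\ge3/4$. With (14) and (15) we arrive at
$$c\,\Phi(t/8)-\frac CH\,\Phi(t)\le Ce^{3H/2}\,\Phi'(t)^{3/2}.$$
Given $A>1$, we choose $H$ large in terms of $A$. Then there is $c_A>0$ such that, for $t\ge t_0$,
$$\Phi(t)\le A\,\Phi(t/8)\quad\Longrightarrow\quad\Phi'(t)\ge c_A\Phi(t)^{2/3}.\tag{16}$$

*Integration.* Let $s\ge t_0$, and suppose first that $\Phi(16s)\le16^3\Phi(s)$. Then (16) applies with $A=16^3$ on the whole interval $[8s,16s]$. There $(\Phi^{1/3})'\ge c$, so $\Phi(16s)\ge cs^3$. Including the opposite case, we always have
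$$\frac{\Phi(16s)}{(16s)^3}\ge\min\Big(\frac{\Phi(s)}{s^3},\,c\Big).$$
By induction, $\Phi(t)\ge ct^3$ for all $t\ge t_0$. Since also $\Phi(t)\le Ct^3$, the hypothesis of (16) holds with one value of $A$ for all large $t$. Hence $\Phi'(t)\ge ct^2$.

Finally, for $0<\varepsilon<1$ and large $L$, Proposition 7 gives
$$ct^2\le\Phi'(t)\le\frac1L\sum_{r<\varepsilon L}r^2m_r+L\,\tau(\varepsilon L)\le C\varepsilon t^2+L\,\tau(\varepsilon L).$$
Fixing a small $\varepsilon$ proves the statement for large $L$. For bounded $L$ it holds because all $m_r$ are positive. ∎

## §6. Pointwise bounds from the covariance estimate

**Proposition 9.** *The estimate (1) holds for every $0<\alpha<1$.*

**Proof.** We may assume that $r$ is large. Put $t=\log r$ and
$$I=\{y\in\mathbb Z:\ |y|\ge r/3,\ |y-r|\ge r/3\},$$
$$\rho_0=\sum_{y\in I}M_{0y}^2,\qquad\rho_r=\sum_{y\in I}M_{ry}^2,\qquad\Pi=\mathbb E[\rho_0\rho_r],\qquad\Gamma=\sum_{y\in I}\mathbb ET_{0ry}.$$
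By Proposition 5, $\Pi$ is finite. Two applications of the Cauchy–Schwarz inequality give $\Gamma\le\sqrt{m_r\Pi}$. By Proposition 7, both $\mathbb E\rho_0$ and $\mathbb E\rho_r$ are at most $Ct^2/r$. By (10), $\operatorname{Cov}(\rho_0,\rho_r)\le C\Gamma$. So $\Pi\le Ct^4/r^2+C\sqrt{m_r\Pi}$, and therefore
$$\Pi\le C\big(t^4/r^2+m_r\big).\tag{17}$$

For the upper bound take $r/3\le y\le2r/3$ and $y'\ge2r$. By (4), $M_{0r}M_{yy'}\le M_{0y}M_{ry'}$. We square, sum over $y,y'$ and use the FKG inequality:
$$m_r\,(r/3-1)\,\tau(2r)\le\Pi.$$
By Proposition 8 the left side is at least $ct^2m_r$. For large $r$ this absorbs the term $Cm_r$ in (17). We obtain
$$m_r\le Ct^2/r^2,\qquad\Pi\le Ct^4/r^2,\qquad\Gamma\le Ct^3/r^2.$$

For the lower bound, Propositions 7 and 8 allow us to fix an integer $A>2$ such that $\tau(2r)-\tau(Ar)\ge ct^2/r$ for all large $r$. Take $2r\le y<Ar$ and $y'\ge2Ar$. Now (4) gives $M_{0y}M_{ry'}\le M_{0r}M_{yy'}$. We square and sum over these $y,y'$. The FKG inequality and Proposition 8 give
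$$\sum_{y,y'}\mathbb E\big[M_{0r}^2M_{yy'}^2\big]\ge\big(\tau(2r)-\tau(Ar)\big)\,\tau(2Ar)\ge ct^4/r^2.$$
On the other hand, all these $y$ belong to $I$. So (10) and Proposition 7 give
$$\sum_{y,y'}\mathbb E\big[M_{0r}^2M_{yy'}^2\big]\le m_r\,Ar\,\tau(Ar)+C\Gamma\le Ct^2m_r+Ct^3/r^2.$$
Comparing the two bounds, we get $m_r\ge ct^2/r^2$ for large $r$. ∎

**Remark.** By Jensen's inequality, (1) gives $\mathbb E\big[\langle\sigma_0\sigma_r\rangle^q\big]\le C(\log2r)^q/r^q$ for $0<q\le2$. We do not determine the exact order of any moment other than the second. The form of the laws $\nu_\alpha$ is essential in Proposition 3, and the argument does not cover other self-dual laws.
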